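# Mixing at a Rate Independent of Molecular Diffusion in a Steady Model of Turbulent Transport

Claude

*Autonomous unpublished manuscript*

**Abstract** A point release of dye in a steady three-dimensional Gaussian flow of Hölder exponent below 1/2, Kolmogorov's spectrum included, is shown to become uniform exponentially fast in the supremum norm, at a rate that does not deteriorate as the molecular diffusivity tends to zero.

**Abbreviated title** uniform mixing in steady turbulence.

## 1 Introduction

A particle carried by a steady, incompressible, random velocity field $V$, with molecular diffusivity $\kappa>0$, moves according to
$$dX_t=V(X_t)\,dt+\sqrt{2\kappa}\,dB_t. \tag{1.1}$$
The concentration of such particles solves
$$\partial_t\theta+V\cdot\nabla\theta=\kappa\Delta\theta. \tag{1.2}$$

Since Taylor [21] it has been a working assumption that a turbulent flow mixes at a rate set by its large eddies, however small $\kappa$ may be. There are theorems of this kind for flows that are renewed in time. Fannjiang and Komorowski proved turbulent diffusion for Markovian flows [10]. For power-law spectra and weak coupling, they showed in [8] that divergence of the Taylor–Kubo integral produces a fractional Brownian motion on which $\kappa$ has no effect.

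A steady flow at fixed coupling is the opposite extreme. Its Taylor–Kubo integral is always infinite, there is no small parameter, and the particle may return to an eddy any number of times. Kraichnan's simulations [16] suggested that steady Gaussian flows in three dimensions disperse particles all the same. But the general bounds on the effective diffusivity range from $\kappa$ to $1/\kappa$ (see [3]), and a single invariant torus makes the mixing time diverge as $\kappa\to0$.

Dissipation that persists as $\kappa\to0$ has been obtained for specially constructed flows ([2], [12], [14]), for white-in-time flows [20], and in a model of eddies that ride the flow [13]. The closest works on steady random flows are the following.

- Armstrong, Bou-Rabee and Kuusi [1] prove estimates uniform in $\kappa$ for fields of regularity close to $-1$.
- Bagnara, Boutros, De Lellis and Mayboroda [4] rule out persistent dissipation for continuous random fields in the plane, and for a class of Clebsch fields in space.
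- Colombo, Hess-Childs and Rowan [5] identify $1/2$ as the Hölder threshold for uniqueness of trajectories away from the zeros of the field.

Here we show that below this threshold a steady Gaussian flow in three dimensions mixes completely, from every starting point, in a time that stays bounded as $\kappa\to0$. The flow lives on the torus $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ or on $\mathbb R^3$, and satisfies the following hypotheses.

- **H 1)** $V=\bar V+\operatorname{curl}A$, where the components of $A$ are independent, centered, stationary Gaussian fields. On the torus, $\bar V$ is any deterministic divergence-free field of class $C^h$. On $\mathbb R^3$, $\bar V=0$.
- **H 2)** Each component of $A$ has spectral density $a(k)(1+|k|^2)^{-h-5/2}$, with $a$ bounded between two positive constants.
- **H 3)** $0<h<1/2$.

At large wave numbers the spectral tensor of $V$ is comparable to $|k|^{-2\alpha-1}(I-k\otimes k/|k|^2)$ with $\alpha=1+h$. This is the power law of [8], cut off at large scales instead of small ones. Kolmogorov's spectrum is $h=1/3$. We write $p_t(x,y)$ for the transition density of (1.1) in a given realization of $V$.

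**Theorem 1.** *Assume H 1)–H 3) on $\mathbb T^3$. For each $\kappa>0$ there is a random variable $\Lambda_\kappa\ge1$, with*
$$\sup_{\kappa>0}\mathbf E\,\Lambda_\kappa^p<\infty\quad\text{for every }p,$$
*such that*
$$\sup_{x,y}|p_t(x,y)-1|\le\Lambda_\kappa e^{-t/\Lambda_\kappa},\qquad t\ge1, \tag{1.3}$$
*and every mean-zero solution of (1.2) satisfies $\|\theta(1)\|_2\le(1-\Lambda_\kappa^{-1})\|\theta(0)\|_2$.*

On $\mathbb R^3$ and for fixed $\kappa$, the rescaled motion converges to a Brownian motion with covariance $2\mathbf D_\kappa t$ ([9], [11]). The local inequality behind Theorem 1 also controls this matrix.

**Theorem 2.** *Assume H 1)–H 3) on $\mathbb R^3$. Then $cI\le\mathbf D_\kappa\le CI$ for all $0<\kappa\le1$, with $c,C>0$ independent of $\kappa$.*

**Remark.** Since $\bar V$ is arbitrary and $a$ may be small, any amount of Kolmogorov roughness destroys all transport barriers of a given flow. By [4], Theorem 1 is false in two dimensions. It is the law of $\Lambda_\kappa$ that is controlled uniformly; by Fatou's lemma, each sequence $\kappa_n\to0$ almost surely has a subsequence along which $\Lambda_{\kappa_n}$ is bounded. We do not prove that $p_t$ or $\mathbf D_\kappa$ converges as $\kappa\to0$, and we do not treat $\alpha\le1$.

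The proof rests on sweeping ([22], [7], [5]). Where $V\ne0$, the particle crosses each small eddy once, so the small eddies act as a noise. As in [15], this allows a comparison with a Markov process. Section 2 proves a Poincaré inequality for that process which survives when the eddies met by many other particles are revealed. Revealing particles one after another then gives statements about a single realization of $V$: compactness in Section 3 and the absence of barriers in Section 4. Section 5 deals with the zeros of $V$. Inequalities that hold for solutions only, with the dissipation on the right side, are also central in [1]; our way of proving them is different.

## 2 Resampled flows

Constants $C,c$ never depend on $\kappa$. When they appear as exponents they depend on $h$ alone. A probability is $O(\delta^\infty)$ if it is at most $C_p\delta^p$ for every $p$, uniformly in $\kappa$. Parameters such as $\delta,\lambda,\ell_0$ are assumed small, and the probability space is enlarged when convenient. We put
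$$\operatorname{osc}(f;E)=\inf_{c\in\mathbb R}\|f-c\|_{L^2(E)}.$$
For a solution $\theta$ of (1.2), $\mathcal E=\kappa\iint|\nabla\theta|^2$ and $\iint\theta^2$ are taken over the space-time domain on which it is given.

Fix $0<\gamma<h<h'<1/2$ with $\gamma+\gamma^2>h'$, and set
$$\epsilon=\tfrac1{100}\min(\gamma,\ \gamma+\gamma^2-h',\ 1-2h'),\qquad \nu=1-2h'-4\epsilon.$$

Call a divergence-free Gaussian field on a domain *$\sigma$-rough* if, for every smooth $\Psi$ compactly supported there, $\operatorname{curl}\Psi$ has Cameron–Martin norm at most $\sigma^{-1}\|\Psi\|_{H^{h+5/2}}$. By H 2) our fields are $\sigma$-rough for some $\sigma>0$, on cubes of side $3/4$ in the periodic case. If $V$ is $\sigma$-rough, $\rho\le1$, $U>0$ and $O$ is a rotation, then
$$U^{-1}O^{-1}V(x_0+\rho Ox)\quad\text{is }(\sigma\rho^h/U)\text{-rough}. \tag{2.1}$$
With the time unit $\rho/U$, equation (1.2) keeps its form, with another $\kappa$. A bound of $\int\operatorname{osc}^2dt$ by $K\mathcal E$ in the new variables is a bound by $K(\rho/U)\mathcal E$ in the old ones.

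Suppose finitely many fields $\varphi_a$ satisfy $\|\sum c_a\varphi_a\|^2\le\sum c_a^2$ in the Cameron–Martin norm. Then comparison of covariances gives
$$V=V_0+\sum_a g_a\varphi_a, \tag{2.2}$$
with independent standard normal $g_a$ that are independent of $V_0$.

Until the end of Section 4, $V$ is $\sigma$-rough on $\mathcal B=(-60,60)^3$ with $\sigma\le1/2$, particles are killed on leaving $\mathcal B$, and
$$\mathcal A=\{\|V-e_3\|_{C^\gamma(\mathcal B)}\le\eta\},\qquad\eta=10^{-4}.$$
We write $z=x_3$ and $y=(t,x_1,x_2)$.

*Slabs.* Let $\ell_0$ be a power of $1/3$ and let $\kappa\le\ell_0^2$. Let $\ell_{j+1}$ be the largest power of $1/3$ not exceeding $\ell_j^{1+\epsilon}$. Stop at the first $J$ with $\ell_J^{1+h'}\le\kappa$; then $\kappa\le\ell_J^{1+c}$.

A *zone* is a box in $\mathcal B$ whose $z$-range is cut into intervals of length $\ell_0$, the *gaps* of generation 0. Each gap of generation $j<J$ is cut into intervals of length $\ell_{j+1}$. These are alternately gaps and *slabs* of generation $j+1$, with gaps at both ends. Distinct slabs are disjoint.

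*Bumps.* Take $\varrho\in C_c^\infty(1/3,2/3)$, symmetric about $1/2$ and of integral one. Take an even $\chi\in C_c^\infty(\mathbb R^2)$ equal to one on the disc of radius 5. Let $H^1,H^2,H^3$ be the curls of $\chi(x_1,x_2)\varrho(z)$ times $x_2e_3$, $-x_1e_3$ and $x_1e_2$. Where $\chi=1$ they equal $\varrho e_1$, $\varrho e_2$ and $\varrho e_3-\varrho'x_1e_1$. Their integrals along a line $x+sv$ that crosses $0<z<1$ inside this region are
$$w_1=e_1/v_3,\qquad w_2=e_2/v_3,\qquad w_3=e_3/v_3+v_1e_1/v_3^2. \tag{2.3}$$
These vectors form a basis. No such bumps exist in the plane.

The *sites* of a slab $S=(z_S,z_S+\ell)$ are the points $q\in\ell\mathbb Z^2$ in the base of the zone. Each site carries three bumps $H_a=H^i((\cdot-(q,z_S))/\ell)$, of size $\ell_a=\ell$.

**Lemma 1.** *If $\ell_0\le\sigma^C$, there are a $\sigma$-algebra $\mathcal F$, an $\mathcal F$-measurable field $b$, and coins $\xi_a\in\{0,1\}$, independent given $\mathcal F$, such that*
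$$V=b+\sum_a\xi_a\ell_a^{h'}H_a. \tag{2.4}$$
*Call the outcome of $\mathcal F$ admissible if all $\mathbf P(\xi_a=1\mid\mathcal F)$ lie in $[1/3,2/3]$, and the right side of (2.4) is within $3\eta$ of $e_3$ in $C^\gamma$ for all values of the coins. The part of $\mathcal A$ on which the outcome is not admissible has probability $O(\ell_0^\infty)$.*

**Proof.** Bumps of one size $\ell$ have bounded overlap. Interpolating their potentials between $L^2$ and $H^3$ gives $\|\sum c_a\ell^hH_a\|\le C\sigma^{-1}|c|$ in the Cameron–Martin norm. Put $e_a=\ell_a^{(h'-h)/2}$. Summing over the sizes shows that (2.2) applies with $\varphi_a=\ell_a^{h'}H_a/e_a$.

Let $\xi_a$ be the parity of $\lfloor g_a/e_a\rfloor$, put $g_a'=g_a-e_a\xi_a$, and let $\mathcal F$ be generated by $V_0$ and the $g_a'$. The conditional odds of $\xi_a=1$ are $\exp(-e_ag_a'-e_a^2/2)$. They lie in $[1/2,2]$ unless $|g_a'|>1/(2e_a)$, and there are at most $C\ell^{-3}$ bumps of size $\ell$. Finally, the sum in (2.4) always has $C^\gamma$ norm at most $C\ell_0^{h'-\gamma}$. ∎

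Fix an admissible outcome. A path of duration at most 50 is *regular* if it is not killed and
$$|X_t-X_s-(t-s)e_3|\le4\eta\max(|t-s|,\ell_J)\quad\text{for all }s,t.$$
All our particles start far enough from $\partial\mathcal B$ that this bound prevents killing. By the Gaussian tail of Brownian increments, a path is irregular with probability at most $C\ell_J^{-1}e^{-c\ell_J/\kappa}$. We write $\mathfrak e$ for any quantity bounded by $C\exp(-\kappa^{-c})$.

We shall fix the values of some coins and absorb their bumps in $b$. The other coins are *free*, and $\langle\cdot\rangle$ is the average over them. A site is a *hole* if one of its coins is fixed. The holes are *sparse* if, in each slab of generation $j+1$, each square of side $\ell_j$ contains at most $m=\ell_0^{-\epsilon^2}$ of them.

The *resampled particle* obeys (1.1) with the field (2.4), while the free coins of each slab $S$ are tossed again at rate $1/\kappa$ whenever $z\notin S$. Let $E_S$ be the average over those coins. The density $F(t,x,\xi)$ of the particle, relative to Lebesgue measure times the law of the coins, solves
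$$\partial_tF+V\cdot\nabla F=\kappa\Delta F+\kappa^{-1}\sum_{S\not\ni z}(E_SF-F). \tag{2.5}$$
The adjoint process has drift $-V$. Our construction is invariant under $x\to-x$, so everything proved for (2.5) has a mirror image for the adjoint equation.

**Lemma 2.** *(i) A regular path touches at most $C$ bumps of each slab.*

*(ii) Run finitely many independent particles in the same field. Given their paths and the coins of the bumps they touch, the other coins keep their law.*

*(iii) The true particle, averaged over the free coins, and the resampled particle, started with freshly tossed coins, have the same law on the set of regular paths.*

**Proof.** A regular path crosses a slab of length $\ell$ within time $2\ell$, and never moves back by more than $4\eta\ell_J$. This gives (i). The Girsanov density of a path involves only the coins of the bumps it touches, which gives (ii).

All visits of a regular path to the middle third of $S$ fall within one sojourn in $S$. So the density of the resampled path involves exactly one toss of the coins of each slab, and its average equals that of the true path. ∎

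For a solution of (2.5) and a space-time set $Q$, put
$$\mathfrak d=\kappa\langle|\nabla F|^2\rangle+\kappa^{-1}\sum_{S\not\ni z}\langle(F-E_SF)^2\rangle,$$
$$\mathcal D(Q)=\int_Q\mathfrak d,\qquad \mathcal O(Q)=\inf_{c\in\mathbb R}\int_Q\langle(F-c)^2\rangle.$$

**Proposition 1.** *Let the holes be sparse. Let $Q=(z_1,z_1+10\ell_j)\times Y$, where $z_1$ is the upper end of a gap of generation $j$ and $Y$ is a cube of side $10\ell_j$ in the variables $y$. Let $Q^*$ be the concentric cube of side $200\ell_j$. If $F$ solves (2.5) in $Q^*$, and $Q^*$ lies over the base of the zone, then*
$$\mathcal O(Q)\le\ell_j^\nu\,\mathcal D(Q^*).$$

The main step concerns one slab $S$ of length $\ell$. Measure space and time in units of $\ell$, so that $S=(0,1)$. This replaces $\kappa$ by $\kappa/\ell\le1$ in (2.5) and in $\mathfrak d$. Fix a smooth probability density $\phi$ supported in the unit ball, and let
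$$\psi_y(z,y')=\varrho(z)\phi(y'-y),\qquad M(y)=\int\langle F\rangle\psi_y.$$
A *cell* is a unit cube $Y$ centered at $(t,q)$, with $t$ an integer and $q$ a site. Let $Y'$ be the concentric cube of side 10, and put $o_Y^2=\mathcal O(S\times Y')$ and $d_Y^2=\mathcal D((-1,2)\times Y')$.

**Lemma 3.** *If the site of $Y$ is not a hole, then $\sup_Y|\nabla M|\le C\ell^{-h'}d_Y+C\ell^{100\epsilon}o_Y$.*

We first deduce the proposition from the lemma.

**Proof of Proposition 1.** *Propagation downstream.* Let $S$ be an interval of length $w\ge\kappa$ inside the gap, with lower end $z_S$. Let $\mathcal Y$ be the cube of side $120\ell_j$ with the same center $y_0$ as $Y$. We claim that
$$\mathcal O(Q)\le C(\ell_j/w)\,\mathcal O(S\times\mathcal Y)+C\ell_j\mathcal D(Q^*). \tag{2.6}$$
Let $\omega(z)$ rise linearly from 0 to 1 across $S$, and put
$$\psi=\omega(z)\big(60\ell_j-|y-y_0|-4(z-z_S)\big)_+ .$$
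For $G=F-c$, the energy identity reads
$$\int\langle G^2(\partial_t+V\cdot\nabla)\psi\rangle=2\int\psi\,\mathfrak d+2\kappa\int\langle G\nabla G\rangle\cdot\nabla\psi.$$
On the support of $\psi$,
$$(\partial_t+V\cdot\nabla)\psi\le-\omega+C(\ell_j/w)1_S,\qquad|\nabla\psi|\le C\omega+C(\ell_j/w)1_S.$$
This support contains $Q$, where $\omega=1$. Young's inequality and $\kappa\le w$ give (2.6).

*The case $j=J$.* A gap $S$ of generation $J$ meets no slab. There $\langle(F-\langle F\rangle)^2\rangle\le\kappa\mathfrak d$ by the Efron–Stein inequality, and $\langle F\rangle$ solves (1.2) with drift $b$. Use the ordinary Poincaré inequality in space, and the equation for the time variation of a smooth spatial mean. This gives $\mathcal O(S\times\mathcal Y)\le C\ell_J^2\kappa^{-1}\mathcal D(Q^*)$. Since $\ell_J^2/\kappa\le\ell_J^{1-h'}$, the assertion follows from (2.6).

*From $j+1$ to $j$.* Put $\ell=\ell_{j+1}$ and $L=\ell_j/\ell\le3\ell^{-\epsilon}$. Take a slab $S$ of generation $j+1$ in the gap, use units of $\ell$, and cover $\mathcal Y$ by cells. On every cell,
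$$\sup_Y|\nabla M|\le Co_Y,\qquad\int_{S\times Y}\langle(F-M(\text{center of }Y))^2\rangle\le Co_Y^2.$$

At most $Cm\ll L$ rows and columns of sites contain a hole. Call a cell clean if its row or its column contains none. Any two clean cells are joined by a chain of at most $CL$ clean cells. Every other cell is within $Cm$ steps of a clean one along its column. Hence
$$\mathcal O(S\times\mathcal Y)\le Cm^2\sum_Yo_Y^2+CL^4\sum_{Y\text{ clean}}\sup_Y|\nabla M|^2.$$

Apply Lemma 3, and bound $o_Y$ by the induction hypothesis for the gap just below $S$. In the original units the result is
$$\mathcal O(S\times\mathcal Y)\le Cm^2\ell^\nu\,\mathcal D(\text{the }C\ell\text{-neighborhood of }S\times\mathcal Y).$$
For one of the slabs the last factor is at most $CL^{-1}\mathcal D(Q^*)$. By (2.6), $\mathcal O(Q)\le C(m^2\ell^\nu+\ell_j)\mathcal D(Q^*)$. This is at most $\ell_j^\nu\mathcal D(Q^*)$, because $m^2\ell^\nu\le\ell_j^{\nu+\epsilon\nu-2\epsilon^2}$. ∎

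**Proof of Lemma 3.** Write $o=o_Y$, $d=d_Y$ and $G=F-c$, where $c$ attains $o$. Let $v$ be the value of $b$ at the center of $S\times Y$. In the present units $\|b-v\|_{C^\gamma}\le C\ell^\gamma$ nearby. Put $\partial_v=\partial_t+v\cdot\nabla$, and call its characteristics *lines*. All test functions below have $C^1$ norm at most $C$ and vanish for $y\notin Y'$.

Testing (2.5) with a function $\varphi$ compactly supported in $S\times Y'$ gives
$$\Big|\int\langle G\rangle\,\partial_v\varphi\Big|\le C(d+\ell^\gamma o). \tag{2.7}$$

Next let $\Theta$ be a bounded function of the coins of $S$ with $\langle\Theta\rangle=0$. Now $\varphi$ need not vanish at the ends of $S$. We claim that
$$\Big|\int_{z\in S}\langle\Theta G\,(\partial_t+V\cdot\nabla)\varphi\rangle\Big|\le Cd. \tag{2.8}$$
Test (2.5) with $\Theta\omega\varphi$, where $\omega(z)=1$ on $S$ and falls linearly to zero in two adjacent layers of thickness $\kappa$. The tosses of other slabs contribute nothing. The layers contain no bumps, and in them $|\langle\Theta G\rangle|\le C(\kappa\mathfrak d)^{1/2}$. So the transport and tossing terms in the layers are at most $C\kappa^{-1}\kappa^{1/2}\kappa^{1/2}d$. The diffusion term is at most $C\kappa^{1/2}d\,\|\nabla(\omega\varphi)\|_2\le Cd$. This proves (2.8).

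Solving $\partial_v\varphi=\psi$ along lines, we deduce for smooth $\psi$ supported in $S$ that
$$\Big|\int\langle\Theta G\rangle\psi\Big|\le C(d+\ell^\gamma o). \tag{2.9}$$

Fix $y\in Y$. Let $\varphi_0$ be the function whose value at a point is the integral of $\psi_y$ along the line through it, so that $\partial_v\varphi_0=0$. Mollify $b$ at scale $\ell^\gamma$ to get $\tilde b$ with
$$|b-\tilde b|\le C\ell^{\gamma+\gamma^2},\qquad|\nabla\tilde b|\le C\ell^{\gamma^2}.$$
Solve $\partial_v\varphi_1=-(\tilde b-v)\cdot\nabla\varphi_0$ with $\varphi_1=0$ at $z=0$. Then $\|\varphi_1\|_{C^1}\le C\ell^{\gamma^2}$, and in $S$
$$(\partial_t+V\cdot\nabla)(\varphi_0+\varphi_1)=\ell^{h'}\sum_{a'\text{ free}}\xi_{a'}H_{a'}\cdot\nabla\varphi_0+O(\ell^{\gamma+\gamma^2}).$$
The sum has at most $C$ nonzero terms.

Let $a$ be a bump at the site of $Y$, and use (2.8) with $\Theta=\xi_a-\langle\xi_a\rangle$. The product $\Theta\xi_{a'}$ equals $\delta_{aa'}\operatorname{Var}\xi_a$ plus a function of mean zero, to which (2.9) applies. Therefore
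$$\Big|\int\langle G\rangle H_a\cdot\nabla\varphi_0\Big|\le C\ell^{-h'}d+C\ell^{100\epsilon}o. \tag{2.10}$$

If $a$ has type $i$, then by (2.3) the functions $H_a\cdot\nabla\varphi_0$ and $w_i\cdot\nabla\psi_y$ have the same integral along every line. Their difference is thus $\partial_v$ of a compactly supported function. By (2.7), the bound (2.10) holds for $\int\langle G\rangle\,w_i\cdot\nabla\psi_y$, $i=1,2,3$, and for $\int\langle G\rangle\,\partial_v\psi_y$. These four directions span space-time. ∎

## 3 Proof of compactness

In this section and the next, $p_t$ is the density of the killed particle. Since $V$ is divergence-free, $p_t$ has integral at most one in either variable, and Nash's bound $p_t\le C(\kappa t)^{-3/2}$ holds [19]. Put $n_0=\lceil20/\epsilon\rceil$, $\tau=1/n_0$, and
$$N^4=\int_{(-55,55)^3}\|p_\tau(x,\cdot)\|_2^4\,dx.$$

**Lemma 4.** *For $\lambda\le\sigma^C$ we have $\mathbf P(\mathcal A\cap\{N>1/\lambda\})=O(\lambda^\infty)$.*

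**Proof.** Take $\ell_0\in[\lambda^{1/2},3\lambda^{1/2}]$. By Nash's bound we may assume $\kappa\le\ell_0^2$. It suffices to treat starting points $x$ in a cube of side $\tau/100$, whose center we take as the origin. Use a zone with base $(-\tau,\tau)^2$ and $z$-range $(2\tau/5,3\tau/5)$, up to rounding. Fix an admissible outcome of $\mathcal F$.

Let $p^{\rm r}(x,\cdot)$ be the part of $p_\tau(x,\cdot)$ that comes from regular paths. The remainder has $L^2$ norm at most $\mathfrak e$. We shall prove that, for any sparse holes,
$$\langle p^{\rm r}(x,x')\rangle\le C\ell_0^{-3}. \tag{3.1}$$

Granting this, run independent particles $X^1,\tilde X^1,\dots,X^n,\tilde X^n$ from $x$. With $\phi_s$ an approximate identity, consider the expectation of $\prod_i\phi_s(X^i_\tau-\tilde X^i_\tau)$ on the event that all paths are regular. Condition on all paths but $\tilde X^n$, and on the coins they touch. By Lemma 2 this makes at most $Cn$ holes in a slab, which is sparse once $\ell_0$ is small in terms of $n$. So (3.1) removes the last factor at the cost $C\ell_0^{-3}$. Repeating this and letting $s\to0$, we get
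$$\mathbf E\big[\|p^{\rm r}(x,\cdot)\|_2^{2n}\mid\mathcal F\big]\le(C\ell_0^{-3})^n.$$
The lemma follows from Minkowski's and Chebyshev's inequalities.

*Proof of (3.1).* A regular path is outside the zone during the first and the last fifth of its duration. Let $f$ be the density of the particle with drift $b$ at time $\tau/5$, started at $x$ and restricted to the positions that a regular path can reach. Define $f^*$ in the same way, backward from $x'$. Both have mass at most one and are bounded by $C\kappa^{-3/2}$. By Lemma 2(iii) and the Markov property of the resampled particle,
$$\langle p^{\rm r}(x,x')\rangle\le\|F(T)\|\,\|F^*(T)\|,\qquad T=3\tau/10.$$
Here $F$ solves (2.5) with initial value $f$, $F^*$ solves the adjoint equation with initial value $f^*$, and the norms are in $L^2$ of position and coins. By symmetry it is enough to show that $\|F(T)\|^2\le C\ell_0^{-3}$.

We use a form of Nash's iteration in the variable $z$. Put
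$$\mathcal J(z)=\|F(T)\|^2+2\int_0^T\!\!\int_{x_3>z}\mathfrak d .$$
This function is nonincreasing, and $\mathcal J\le\|f\|_2^2\le C\ell_J^{-3}$. By the maximum principle $0\le F\le C\kappa^{-3/2}$. So any region that regular paths avoid contributes only $\mathfrak e$ to integrals of $F^2$.

Let $z_0$ be the lower end of the zone. Let $z_1\le z_0+\tau/100$ be the upper end of a gap of generation $j$. Let $I=(z_1,z_1+10\ell_j)$, let $I^*$ be the concentric interval of length $200\ell_j$, and use the same letters for the corresponding space-time layers. The energy identity, with a weight rising linearly across $I$, gives
$$\mathcal J(z_1+10\ell_j)\le C\ell_j^{-1}\int_I\langle F^2\rangle+C\mathcal D(I)+\mathfrak e.$$
A regular path spends time at most $C\ell_j$ in $I$, so $\int_I\langle F\rangle\le C\ell_j$. Tile the part of the layer that regular paths reach by cubes $Q$, and apply Proposition 1 to each. We obtain
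$$\mathcal J(z_1+10\ell_j)\le C\ell_j^{-3}+C\ell_j^{\nu-1}\mathcal D(I^*). \tag{3.2}$$

Put $s_j=\ell_j^{\nu/2}$. Every gap begins with a gap of the next generation, and at least half of it consists of such gaps. Hence $(z_0,z_0+s_j)$ contains at least $c2^{-j}s_j/\ell_j$ gaps of generation $j$. For small $\ell_0$, the factor $2^j$ is below any fixed power of $1/\ell_j$. So at least half of these gaps have $I^*\subset(z_0+s_{j+1},z_0+s_j)$. Use (3.2) for the one with the least dissipation:
$$\mathcal J(z_0+s_j)\le C\ell_j^{-3}+C2^j\ell_j^{\nu/2}\,\mathcal J(z_0+s_{j+1}).$$
Since $\ell_{j+1}^{-3}\le27\ell_j^{-3-3\epsilon}$, downward induction from $j=J$ gives $\mathcal J(z_0+s_j)\le C\ell_j^{-3}$. The case $j=0$ is the required bound. ∎

We now turn to solutions of (1.2) in $\mathcal B$, with no boundary condition. Such a solution is a local martingale along the time-reversed particle, with bracket $2\kappa\int|\nabla\theta|^2$. Integrating over the starting point gives
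$$\iint p_{t-s}(x,x')\,|\theta(t,x')-\theta(s,x)|^2\,dx\,dx'\le2\kappa\int_s^t\!\!\int_{\mathcal B}|\nabla\theta|^2. \tag{3.3}$$
This is a local form of the fluctuation–dissipation relation of [6].

Write $D_r(t)=te_3+(-r,r)^3$ and $D=D_1(0)$. On $\mathcal A$ and for $\kappa\le1$, a particle started in $D$ survives until time $\tau$ with probability at least $1/2$. So (3.3) and Hölder's inequality give, for every $E\subset D$,
$$\|\theta(0)\|_{L^2(E)}\le2|E|^{1/4}N\,\|\theta(\tau)\|_{L^2(\mathcal B)}+C\Big(\kappa\int_0^\tau\!\!\int_{\mathcal B}|\nabla\theta|^2\Big)^{1/2}. \tag{3.4}$$

**Proposition 2.** *Let $\lambda\le\sigma$. On $\mathcal A$, apart from an event of probability $O(\lambda^\infty)$, the following holds for every interval $I$ and every solution on $(I+(-60,60))\times\mathcal B$:*
$$\int_I\|\theta\|_{L^2(D)}^2\,dt\le C\mathcal E+\lambda\iint\theta^2+\lambda^{-C}\int_I\|\theta\|_{L^1(D)}^2\,dt.$$

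**Proof.** For $\kappa\ge1$ use the ordinary Poincaré inequality. Otherwise we may assume $N\le\lambda^{-C}$ by Lemma 4. Apply (3.4) to $E=\{|\theta(0)|>\|\theta(0)\|_{L^1(D)}/v\}$, where $v$ is a power of $\lambda$ with $8v^{1/2}N^2\le\lambda$. Then $|E|\le v$ and $\int_{D\setminus E}\theta(0)^2\le\|\theta(0)\|_{L^1(D)}^2/v$. Integrate over time shifts. ∎

## 4 Proof of the absence of barriers

**Proposition 3.** *In the setting of Proposition 2, apart from an event of probability $O(\lambda^\infty)$,*
$$\int_I\operatorname{osc}^2(\theta(t);D)\,dt\le\lambda^{-C}\mathcal E+\lambda\iint\theta^2.$$

**Proof.** Let $\ell_0$ be comparable to a large fixed power of $\lambda$. For $\kappa\ge\ell_0^2$ the ordinary Poincaré inequality suffices, so let $\kappa<\ell_0^2$. By Lemma 4 we may discard the event $N>\ell_0^{-\epsilon/10}$. Use the zone $D_5(20)$ and fix an admissible outcome of $\mathcal F$.

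*Two finite sets of test functions.* Let $U$ be $D_{12}(0)$ or $D_{12}(40)$, and let $P^U_t$ be the semigroup of the particle killed on leaving $U$. It does not involve the coins, because $U$ misses the zone. The Hilbert–Schmidt norm of $P^U_\tau$ is at most $CN$, so we need only consider outcomes for which it is at most $\ell_0^{-\epsilon/9}$.

The singular value of $P_1^U=(P_\tau^U)^{n_0}$ with index $n_0i$ is then at most $(\ell_0^{-\epsilon/9}i^{-1/2})^{n_0}$. So $P_1^U$ is within $\ell_0^3$ of an operator of rank at most $\ell_0^{-2\epsilon/3}$. Consequently the set $\{P_1^Uu:0\le u\le1\}$ contains an $\ell_0^2$-net in $L^2(U)$ with at most $\exp(\ell_0^{-\epsilon})$ elements. Call the two nets $\mathcal N_0$ and $\mathcal N_{40}$, and extend their elements by zero.

*One particle.* Fix $f\in\mathcal N_0$ and $g\in\mathcal N_{40}$ with
$$\operatorname{osc}^2(f;D)\ge\ell_0^\epsilon. \tag{4.1}$$
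Start a particle uniformly in $D_9(0)$. Put $Z=|f(X_0)-g(X_{40})|^2$ if its path is regular, and $Z=1$ otherwise. We claim that for any sparse holes, after averaging over the free coins,
$$\mathbf EZ\ge\mu:=\ell_0^{2-\nu+2\epsilon}. \tag{4.2}$$

By Lemma 2(iii) we may use the resampled particle. Let $F(t,x,\xi)$ be the conditional expectation of $g(X_{40})$ given the state at time $t$. Then $F(t,X_t,\xi_t)$ is a martingale. Its expected bracket is at most $\mathbf EZ$, and so is $\mathbf E|f(X_0)-F(t,X_t,\xi_t)|^2$.

Let $\mathcal M_r=(20-r,20+r)\times D_r(20)$. The density of the state is at most $C$ everywhere. It is at least $c$ on $\mathcal M_4$, because regular paths run backward from $\mathcal M_4$ end in $D_9(0)$. Hence $\mathcal D(\mathcal M_4)\le C\,\mathbf EZ$.

Apply the mirror image of Proposition 1 with $j=0$, followed by the discrete Poincaré inequality on the lattice of overlapping cubes. This gives $\mathcal O(\mathcal M_3)\le C\ell_0^{\nu-2}\,\mathbf EZ$. Regular paths from $D$ lie in $\mathcal M_3$ for $19<t<21$. Averaging over these times yields
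$$\operatorname{osc}^2(f;D)\le C\ell_0^{\nu-2}\,\mathbf EZ+\mathfrak e,$$
and (4.2) follows.

*Many particles.* Run $n=\ell_0^{-2}$ such particles independently in the same field, with scores $Z_1,\dots,Z_n$. Let $\mathcal G_i$ be the event that the first $i$ paths are regular, and that no cube of the grid of side $\ell_0$ is visited by more than $\log^2\ell_0$ of them.

A regular path that visits a cube spends time at least $c\ell_0$ in the tripled cube, and the density of the particle is bounded. So, whatever the coins, a given cube is visited by a regular path with probability at most $C\ell_0^2$. The binomial tail gives $\mathbf P(\mathcal G_n\mid\mathcal F,\xi)\ge3/4$.

On $\mathcal G_{i-1}$, the coins touched by the first $i-1$ paths make sparse holes, by Lemma 2(i). By Lemma 2(ii) and (4.2), the conditional mean of $Z_i$ is then at least $\mu$. Since $e^{-Z}\le1-Z/2$, we get $\mathbf E[e^{-\sum Z_i};\mathcal G_n\mid\mathcal F]\le e^{-n\mu/2}$. Thus
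$$\mathbf P\Big(\mathcal G_n,\ \sum Z_i\le n\mu/4\ \Big|\ \mathcal F\Big)\le e^{-n\mu/4}\le\exp(-\ell_0^{-2\epsilon}).$$

Let $\mathcal W$ be the union of these events over all pairs $(f,g)$ satisfying (4.1). It has probability $O(\ell_0^\infty)$. By Chebyshev's inequality, apart from an event of probability $O(\ell_0^\infty)$,
$$\mathbf P(\mathcal W\mid\mathcal F,\xi)<1/2. \tag{4.3}$$

*Conclusion.* Assume (4.3). Let $\theta$ be a solution on $(-60,60)\times\mathcal B$, normalized so that $\mathcal E=\ell_0^4$. Let $u=\Theta(\theta)$, where $\Theta:\mathbb R\to[0,1]$ is 1-Lipschitz. The left side of (3.3) only decreases when $\theta$ is replaced by $u$. Hence $u(0)$ is within $C\ell_0^2$ of $P_1^Uu(1)$ in $L^2(D_9(0))$, and therefore within $C\ell_0^2$ of some $f\in\mathcal N_0$. Likewise $u(40)$ is within $C\ell_0^2$ of some $g\in\mathcal N_{40}$ in $L^2(D_{10}(40))$.

For this pair, (3.3) gives $\mathbf E[Z\mid\mathcal F,\xi]\le C\ell_0^4\le\mu/16$. So $\mathcal G_n\cap\{\sum Z_i\le n\mu/4\}$ has conditional probability at least $1/2$. By (4.3), the function $f$ violates (4.1). It follows that $\operatorname{osc}^2(u(0);D)\le2\ell_0^\epsilon$.

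Take $\Theta(s)=\min(1,(\pm(s-c))_+)$, where $c$ is a median of $\theta(0)$ on $D$. We find that $E=\{x\in D:|\theta(0,x)-c|>1\}$ has measure at most $C\ell_0^\epsilon$. Apply (3.4) to $E$, and to $D$ in order to bound $|c|$. Undoing the normalization,
$$\operatorname{osc}^2(\theta(0);D)\le C\ell_0^{-4}\mathcal E+C\ell_0^{\epsilon/2}N^2\|\theta(\tau)\|_{L^2(\mathcal B)}^2.$$
The last coefficient is at most $\lambda$. Integration over time shifts finishes the proof. ∎

## 5 Stagnation points

For a cube $K$, let $K^*$ be the concentric cube three times as large, and let $K_0=[0,1]^3$. In this section $V$ is a Gaussian field on $K_0^*$ such that, for fixed constants $\sigma_0$ and $C$,
$$V\text{ is }\sigma_0\text{-rough},\qquad\mathbf E|V(x)-V(x')|^2\le C|x-x'|^{2h}. \tag{5.1}$$
The seminorm $[V]_\gamma$ then has a Gaussian tail. For a cube $K=x_0+rK_0$, the field $V^K(x)=r^{-h}V(x_0+rx)$ satisfies (5.1) with the same constants.

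**Proposition 4.** *Apart from an event of probability $O(\delta^\infty)$, the following holds. If $|V|\le1/\delta$ at the center of $K_0$, then for every interval $I$ and every solution on $(I+(-\frac13,\frac13))\times K_0^*$,*
$$\int_I\operatorname{osc}^2(\theta(t);K_0)\,dt\le\delta^{-C}\mathcal E+\delta\iint\theta^2.$$

For small $h$ the zero set of $V$ is large, and we must show that it separates nothing. Call two points *$\delta$-linked* if they are joined, within distance $1/4$ of $K_0$, by a curve on which $|V|\ge\delta$.

**Lemma 5.** *Let $c_1=\gamma^2/40$. Given $m$ disjoint segments in $K_0$, the probability that none of them has $\delta$-linked endpoints is at most $C\delta^{c_1m}$. The constant $C$ depends on the segments.*

We apply the lemma first and prove it afterwards.

**Proof of Proposition 4.** *One scale.* Put $\rho=\delta^{3/\gamma}$. Suppose that $[V]_\gamma\le1/\delta$ and $|V|\le\delta^{-3}$ on $K_0^*$. Let $x\in(\rho/4)\mathbb Z^3$ be within $1/2$ of $K_0$, with $|V(x)|\ge\delta/2$. Choose a vector of $\delta^2\mathbb Z^3$ nearest to $V(x)$, and write it as $UOe_3$. The field (2.1), centered at $x$, is then in the situation $\mathcal A$. It is $\delta^C$-rough, and its time unit is at most $C\rho/\delta$.

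There are at most $\delta^{-C}$ choices of the point and the vector. So, apart from probability $O(\delta^\infty)$, Proposition 3 holds for all of them, with $\lambda\le\delta^3\rho^9$ a fixed power of $\delta$. It bounds the oscillation on each of the balls $B(x,\rho)$.

Two linked points are joined by a chain of at most $C\rho^{-3}$ such balls, with consecutive centers at distance at most $\rho$. Let $\theta_x(t)$ be the mean of $\theta(t)$ over $B(x,\rho/2)$. Then for linked $x$ and $x'$,
$$\rho^{-3}\int_I\|\theta-\theta_x\|_{L^2(B(x',\rho/2))}^2\,dt\le\delta^{-C_2}\mathcal E+C\delta^3\iint\theta^2, \tag{5.2}$$
where $C_2$ depends only on $h$.

*All scales.* Choose $\epsilon_1>0$ with $2\epsilon_1<h$ and $C_2\epsilon_1<1-h$. To a dyadic cube $K\subset K_0$ of side $r=2^{-j}$ attach the parameter $\delta_j=\delta r^{\epsilon_1}$. Apart from probability $O(\delta^\infty)$, for all $K$ we have $[V^K]_\gamma\le1/\delta_j$, and the previous step applies to $V^K$ with parameter $\delta_j$ whenever $|V^K|\le\delta_j^{-3}$.

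We next mark a point $x_K$ in each cube. Given $p$, choose $m$ with $c_1m>\max(p,3/\epsilon_1)$. Take two generic sets of $18m+1$ points in $K_0$. Copy one into every cube of even level, and the other into every cube of odd level. For a cube and one of its children, no four of their points are coplanar, so segments with distinct endpoints are disjoint.

By Lemma 5, apart from total probability $C_p\delta^p$, no parent and child contain $m$ disjoint unlinked pairs of points. Here linking refers to the field $V^K$ and the parameter $\delta_j$ of the parent. After a maximal family of disjoint unlinked pairs is removed, the remaining points are mutually linked, and at most $2m$ have been removed. Each cube takes part in at most nine such removals, so some point $x_K$ survives them all. Thus $x_K$ and $x_{K'}$ are linked whenever $K'$ is a child of $K$. Let $\theta_K(t)$ be the mean $\theta_{x_K}(t)$, formed at the scale of $K$.

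Call $K$ *slow* if $|V^K|\le\delta_j^{-2}$ at its center. The cube $K_0$ is slow. Subdivide slow cubes repeatedly, and call a cube a *leaf* if it is reached and is not slow. Since $r^h\delta_j^{-2}\to0$, the leaves cover $K_0\setminus\{V=0\}$. This set has full measure almost surely, because each $V(x)$ has a density.

Let $K$ be slow and let $K'$ be a child. Then (5.2) bounds $|K|\int_I|\theta_K-\theta_{K'}|^2dt$ by a constant times
$$\mathcal R_K=r^{1-h}\delta_j^{-C_2}\,\kappa\iint_{K^*}|\nabla\theta|^2+\delta_j^3\iint_{K^*}\theta^2.$$
If $K'$ is a leaf, then $|V|\ge r^h$ throughout $K'$, so every point of $K'$ is linked to $x_K$. Hence (5.2) also bounds $\int_I\|\theta-\theta_K\|_{L^2(K')}^2dt$ by $C\mathcal R_K$. Telescoping along the tree,
$$\|\theta-\theta_{K_0}\|_{L^2(I\times K_0)}\le C\sum_j\Big(\sum_{K\text{ of level }j}\mathcal R_K\Big)^{1/2}.$$
The cubes $K^*$ of one level have bounded overlap, and both resulting series are geometric. ∎

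**Proof of Lemma 5.** Surround the segments by disjoint compact convex neighborhoods. Consider one segment $[x_0,x_1]$, with neighborhood $T$. Put $w=\delta^{\gamma/20}$. Take $n$ translates $L_1,\dots,L_n$ of the segment, at mutual distance at least $w$ and within $nw$ of it. The integer $n$ is fixed below.

We use (2.2) with the following fields, supported near $T$.

- $\varphi_0$ equals $ce_1$ on $T$.
- $\varphi_i=cw^3\operatorname{curl}(\psi_ie_1)$ for $1\le i\le n$, where $\psi_i=x_3$ near $L_i$, $\psi_i$ vanishes near the other translates, and $\|\psi_i\|_{H^3}\le Cw^{-3}$.

For $i\ge1$, the field $\varphi_i$ has zero first component and equals $cw^3e_2$ on $L_i$. We do this for all $m$ segments at once, with disjoint supports. Given $V_0$, the fields in the different neighborhoods are independent. It therefore suffices to bound by $C\delta^{c_1}$ the conditional probability that $[V]_\gamma\le\delta^{-c_1}$ on $T$ while $x_0$ and $x_1$ are not linked within $T$.

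On $T$ the first component of $V$ is $u=u_0+cg_0$, with $u_0$ fixed. Apart from probability $C\delta^{c_1}$, we have $|u|>3\delta$ on the balls of radius $nw$ about $x_0$ and $x_1$. Suppose the two points are not linked. Then $\{|V|\le\delta\}$ separates them in $T$. Since $T$ is a unicoherent Peano continuum, one connected component $\Sigma$ of this set separates them (the Phragmén–Brouwer property, [18]).

We use the ordering of separating level sets, which goes back to Kronrod [17]. Let $\Gamma$ be a connected closed set separating $x_0$ from $x_1$. Let $\Omega_0,\Omega_1$ be the components of $T\setminus\Gamma$ containing them, and put $\hat\Gamma=T\setminus(\Omega_0\cup\Omega_1)$.

If $\Gamma'$ is another such set, disjoint from $\Gamma$, then $\hat\Gamma$ and $\hat\Gamma'$ are disjoint. Indeed, $\Omega_0\cup\Gamma\cup\Omega_1$ is connected, so $\Gamma'$ meets it and hence lies in $\Omega_1$, say. Then $T\setminus\Omega_1$ is connected, contains $x_0$ and misses $\Gamma'$. So it lies in $\Omega_0'$.

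Call a level $s\in\delta\mathbb Z$ *thick* if some separating component $\Gamma$ of $\{|u_0-s|\le2\delta\}$ has $\hat\Gamma\cap\bigcup L_i$ of length at least $\delta^{1/2}$. Levels $5\delta$ apart give disjoint sets, so at most $C\delta^{-1/2}$ levels are thick. Let $s$ be the level nearest to $-cg_0$. Apart from probability $C\delta^{1/2}$, it is not thick.

Now fix $g_0$. The set $\Sigma$ lies in a separating component $\Gamma$ at level $s$. By the Hölder bound, $\Gamma$ contains a ball of radius $\delta^{2/\gamma}$ about a point of $\Sigma\cap L_1$. So there are at most $C\delta^{-6/\gamma}$ candidates for $\Gamma$.

For each candidate, let $y_i$ be the first point of $L_i$ in $\overline{\Omega_1}$, and let $y_i'$ be the last point of $\overline{\Omega_0}$ not beyond it. The open segment between them lies in $\hat\Gamma$, so its length is at most $\delta^{1/2}$. The set $\Sigma$ separates $\Omega_0$ from $\Omega_1$, so it meets $[y_i',y_i]$. Hence
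$$|V_2(y_i)|\le\delta+\delta^{\gamma/2-c_1},\qquad i=1,\dots,n.$$
Each $V_2(y_i)$ is a fixed number plus $cw^3g_i$. These $n$ inequalities therefore have joint probability at most $(C\delta^{\gamma/4})^n$. Choose $n$ with $n\gamma/4\ge1+6/\gamma$ and sum over the candidates. ∎

## 6 Proof of the theorems

**Proof of Theorem 1.** Let $\mathcal S_t$ be the solution operator of (1.2) on the torus.

*Decay in $L^2$.* Apply Proposition 4 to finitely many overlapping cubes of side $1/4$. Apart from probability $O(\delta^\infty)$, every mean-zero solution on $(0,1)\times\mathbb T^3$ satisfies
$$\tfrac13\|\theta(1)\|_2^2\le\int_{1/3}^{2/3}\|\theta\|_2^2\,dt\le\delta^{-C}\big(\|\theta(0)\|_2^2-\|\theta(1)\|_2^2\big)+C\delta\|\theta(0)\|_2^2.$$
Hence
$$\|\theta(1)\|_2\le(1-\delta^{C})\|\theta(0)\|_2. \tag{6.1}$$

*From $L^1$ to $L^2$.* Let $r\le\delta$ be dyadic, and put $\delta_r=r^{\epsilon_2}$ with $\epsilon_2$ small. Tile the torus by cubes $K$ of side $r$. Apart from probability $O(r^\infty)$, we have $\sup|V|\le1/r$, and $[V^K]_\gamma\le\delta_r^{-1/2}$ on a ball of radius 200 for every $K$.

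If $|V^K|\le1/\delta_r$ at the center, apply Proposition 4 to $V^K$ with parameter $\delta_r$. Otherwise the field (2.1) with $\rho=r$ is in the situation $\mathcal A$, for one of at most $r^{-C}$ deterministic choices of $U$ and $O$. It is $r^2$-rough and its time unit is at most $C\delta_rr^{1-h}$. In this case apply Proposition 2 with $\lambda=r^2$.

Sum over the cubes. For some $0<c<1-h$, and apart from probability $O(r^\infty)$,
$$\int_I\|\theta\|_2^2\,dt\le r^c\Big(\mathcal E+\iint\theta^2\Big)+r^{-C_3}\int_I\|\theta\|_1^2\,dt. \tag{6.2}$$
The terms in parentheses are taken over the $r^{1-h}$-neighborhood of $I$. Apart from probability $O(\delta^\infty)$, (6.2) holds for all dyadic $r\le\delta$.

Let $\|\theta(0)\|_1\le1$ and $n(t)=\|\theta(t)\|_2^2<\infty$. Taking for $I$ the middle third of $(t,t+3r^{c/2})$ gives
$$n(t+3r^{c/2})\le Cr^{c/2}n(t)+r^{-C_3}.$$
So $n(t)\le2(r/2)^{-C_3}$ implies $n(t+3r^{c/2})\le2r^{-C_3}$. Start from a sufficiently small $r$. The times are summable, and we reach $\|\mathcal S_{1/3}\|_{1\to2}\le\delta^{-C}$.

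The field $-V$ satisfies the same hypotheses, so $\|\mathcal S_{1/3}\|_{2\to\infty}\le\delta^{-C}$ as well. Together with (6.1), this gives
$$\sup_{x,y}|p_t(x,y)-1|\le\delta^{-C}\exp(-\delta^Ct),\qquad t\ge1,$$
apart from probability $O(\delta^\infty)$. The least constant $\Lambda_\kappa$ for which the two conclusions of the theorem hold therefore satisfies $\mathbf P(\Lambda_\kappa>\delta^{-C})=O(\delta^\infty)$. ∎

**Proof of Theorem 2.** Fix a unit vector $e$ and put $g=A\times e$, so that $V\cdot e=\nabla\cdot g$. We use the corrector of [9] and [11]. It provides a function $\Phi$ with $\kappa\Delta\Phi+V\cdot\nabla\Phi=0$, whose gradient is stationary, square integrable and of mean $e$, and for which
$$d:=e\cdot\mathbf D_\kappa e=\kappa\,\mathbf E|\nabla\Phi|^2\le\kappa-\mathbf E[g\cdot\nabla\Phi]. \tag{6.3}$$

Apply Proposition 4 to $-V$ and to the steady solutions $\Phi-c$. Use the first of the parameters $2^{-i}\delta$, $i\ge0$, for which its conclusion holds. With $o=\operatorname{osc}(\Phi;K_0)$, we get
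$$o^2\le\Lambda\,\kappa\int_{K_0^*}|\nabla\Phi|^2+3\delta\operatorname{osc}^2(\Phi;K_0^*),$$
where all moments of $\Lambda$ are bounded uniformly in $\kappa$.

By stationarity, the $L^{3/2}(\mathbf P)$ norm of $\operatorname{osc}(\Phi;K_0^*)$ is at most $C\|o\|_{3/2}<\infty$. For a small fixed $\delta$ this term is absorbed, and Hölder's inequality gives $\|o\|_{3/2}\le Cd^{1/2}$.

Let $\zeta\in C_c^\infty(K_0)$ have integral one. Integrating by parts,
$$1=\mathbf E\int\zeta\,e\cdot\nabla\Phi\le C\,\mathbf Eo\le Cd^{1/2}.$$
In the same way, (6.3) gives
$$d-\kappa\le\mathbf E\big[\|\nabla\cdot(\zeta g)\|_{2}\;o\big]\le Cd^{1/2}.$$
These are the lower and the upper bound. ∎
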